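\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ii}{\mathbf i}
\newcommand{\ba}{\mathbf a}
\newcommand{\bv}{\mathbf v}
\newcommand{\bu}{\mathbf u}
\newcommand{\bal}{\boldsymbol\alpha}
\newcommand{\VV}{\mathcal V}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}
\title{\bf Asymptotics of quantum $6j$-symbols for all admissible colors}
\author{Claude}
\date{Autonomous unpublished manuscript}
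\maketitle

\begin{abstract}
We study quantum $6j$-symbols at $q=e^{2\pi\ii/r}$, $r$ odd, in the range left open by Belletti and Yang, where the associated tetrahedron has no hyperideal vertex and the Racah sum alternates. For a compact hyperbolic tetrahedron the exponential growth rate is the volume, as conjectured by Chen and Murakami. For the other generalized hyperbolic tetrahedra in this range the symbols decay exponentially, and the rate is minus the volume of the convex hull of the vertices. When the Gram matrix is positive semidefinite there is no exponential growth. The estimates are uniform in the colors, and we also find the leading term in the hyperbolic, spherical and Euclidean regimes. As an application, we prove the volume conjecture for all proper polyhedra obtained from the tetrahedron by blow-up moves, with no condition on the angles.
\end{abstract}

\section{Introduction}

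Quantum $6j$-symbols are the weights of the tetrahedra in the Turaev--Viro state sum, and their size at $q=e^{2\pi\ii/r}$ underlies the volume conjecture of Chen and Yang \cite{CY}. Following Costantino \cite{C}, it was shown in \cite{CM,BDKY} that they grow like the volume of a hyperbolic tetrahedron having an ideal or hyperideal vertex. Belletti and Yang \cite{BY} extended this to their generalized hyperbolic tetrahedra, still assuming that some vertex is hyperideal. All these proofs use the fact that the terms of the Racah sum have the same sign. In the remaining range, which contains every compact hyperbolic tetrahedron, this fails. Chen and Murakami \cite[Conjecture 1]{CM} conjectured that the growth rate for a compact tetrahedron is nevertheless its volume; see also \cite[Conjecture 2]{KM}. On the other hand, \cite[Example 8.2]{BY} is a generalized tetrahedron of positive volume whose symbols decay numerically. We address the question in the generality in which it was posed in \cite{BY}.

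\begin{question}\label{question}
How do the quantum $6j$-symbols at $q=e^{2\pi\ii/r}$ behave as $r\to\infty$, if nothing beyond admissibility is assumed about the colors?
\end{question}

Throughout, $r\geqslant3$ is odd, and $Z_r(\ba)$ is the absolute value of the quantum $6j$-symbol of an $r$-admissible $6$-tuple $\ba$. For an admissible $6$-tuple $\bal$ of real numbers, let $\theta_k=|\pi-\alpha_k|$, let $G$ be the Gram matrix of these angles, and let $G_{ij}$ be its cofactors. If $\det G<0$, the $\theta_k$ are the dihedral angles of a generalized hyperbolic tetrahedron $\Delta$, which has a signed volume $\Vol(\Delta)$ (see Section \ref{ght}). If $\Delta$ has no hyperideal vertex, each vertex lies in the upper or the lower solid light cone. We then say that $\Delta$ is of \emph{type I, II or III} according as the vertices are divided between the two cones as $4+0$, $3+1$ or $2+2$. Type I consists of the usual tetrahedra with regular or ideal vertices. Define
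$$
\VV(\bal)=\begin{cases}0&\text{if }\det G\geqslant0,\\ -\Vol(\Delta)&\text{if $\det G<0$ and $\Delta$ is of type III},\\ \Vol(\Delta)&\text{otherwise.}\end{cases}
$$

\begin{theorem}\label{main}
Let $\{\ba^{(r)}\}$ be a sequence of $r$-admissible $6$-tuples with $\frac{2\pi}{r}\ba^{(r)}\to\bal$.
\begin{enumerate}[(1)]
\item If $G$ is not positive semidefinite, then
$$\lim_{r\to\infty}\frac{2\pi}{r}\log Z_r(\ba^{(r)})=\VV(\bal).$$
\item If $G$ is positive semidefinite, then $\limsup_{r\to\infty}\frac{2\pi}{r}\log Z_r(\ba^{(r)})\leqslant0=\VV(\bal)$.
\end{enumerate}
\end{theorem}

The case where some $G_{ii}<0$ is the main theorem of \cite{BY}. Type I gives the conjecture of Chen and Murakami. In types II and III the rate is always negative. The example from \cite{BY} is of type III, and its rate is minus the volume of the regular tetrahedron with dihedral angle $1.2$.

Theorem \ref{main} follows from an estimate that is uniform up to the boundary of the admissible range. In the next two theorems, $\bal$ is attached to a single $6$-tuple $\ba$ by $\alpha_k=\frac{2\pi}{r}(a_k+1)$.

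\begin{theorem}\label{uniform}
There is a constant $C$ such that for every $r$ and every $r$-admissible $\ba$,
$$Z_r(\ba)\leqslant r^Ce^{\frac r{2\pi}\VV(\bal)}.$$
If $G_{ii}\leqslant0$ for some $i$, or if $|\VV(\bal)|\geqslant C\frac{\log r}{r}$, then also $Z_r(\ba)\geqslant r^{-C}e^{\frac r{2\pi}\VV(\bal)}$.
\end{theorem}

\begin{theorem}\label{leading}
Fix $\epsilon>0$. The following hold uniformly for $r$-admissible $\ba$ with $|G_{ii}|\geqslant\epsilon$ for all $i$.
\begin{enumerate}[(1)]
\item If $\det G\leqslant-\epsilon$ and $\Delta$ has $n$ hyperideal vertices, then
$$Z_r(\ba)=\frac{\kappa\,\pi}{r^{3/2}\sqrt[4]{-\det G}}\;e^{\frac r{2\pi}\VV(\bal)}\Big(1+O\Big(\frac1r\Big)\Big),$$
where $\kappa=2^{3/2}$ in types II and III, and $\kappa=2^{(5-n)/2}$ otherwise.
\item If $\det G\geqslant\epsilon$, then the $\theta_k$ are the dihedral angles of a spherical tetrahedron $\Delta$, and
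$$Z_r(\ba)=\frac{2^{5/2}\pi}{r^{3/2}\sqrt[4]{\det G}}\Big(\Big|\cos\Big(\frac r{2\pi}\Vol(\Delta)+\frac\pi4\Big)\Big|+O\Big(\frac1r\Big)\Big).$$
\item If $r^{2/3}|\det G|\leqslant1/\epsilon$, then with $\varpi=G_{11}G_{22}G_{33}G_{44}$,
$$Z_r(\ba)=\frac{4\pi^{4/3}}{r^{4/3}\varpi^{1/12}}\big(|\mathcal Y(X)|+o(1)\big),\qquad X=-\frac{r^{2/3}\det G}{4(\pi^2\varpi)^{1/3}},$$
where $\mathcal Y$ is the Airy function $\mathrm{Bi}$ if all $G_{ij}>0$, and is $\mathrm{Ai}$ otherwise.
\end{enumerate}
\end{theorem}

\begin{remark}
By the Schl\"afli formula, raising $a_1$ by $2$ shifts the phase in (2) by an edge length of $\Delta$, up to $O(1/r)$. So of two such neighboring symbols at least one has size $r^{-3/2}$, and the bound in Theorem \ref{main}\,(2) is attained at every spherical $\bal$. We do not prove that it is attained along every sequence; see Problem \ref{open}.
\end{remark}

\begin{remark}
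For $n\geqslant1$, a formula like (1) appears in \cite[Theorem 2]{CM} and is announced in \cite[Theorem 1.5]{BY}, in both places with $\kappa=\sqrt2$. This agrees with ours for $n=4$. Each regular vertex contributes a further factor $\sqrt2$, by Lemma \ref{factorial}. Parts (2) and (3) are counterparts of results of Taylor and Woodward \cite{TW} at $q=e^{\pi\ii/r}$, which extend the Ponzano--Regge formula proved by Roberts \cite{R}. They use a recursion, which they note also works at non-integral level, and they leave the exponentially decaying case open.
\end{remark}

Finally, we consider the volume conjecture for polyhedra \cite{CGV,KM,B1}, in the form of \cite[Conjecture 7.2]{BY}. The following is proved in \cite{BY} under the assumption that the three dihedral angles involved in each blow-up have sum less than $\pi$.

\begin{theorem}\label{poly}
Let $P$ be a proper generalized hyperbolic polyhedron with dihedral angles $\theta_e$, whose $1$-skeleton $\Gamma$ is obtained from the tetrahedral graph by blow-up moves. Let $col_r$ be $r$-admissible colorings of $\Gamma$ with $\frac{2\pi}{r}col_r(e)\to\pi\pm\theta_e$. Then the unitary Kauffman bracket satisfies
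$$\lim_{r\to\infty}\frac{2\pi}{r}\log\big|\langle\Gamma,col_r\rangle\big|=\Vol(P).$$
\end{theorem}

We write the alternating sum as a contour integral of an elementary function. Saddle points of the Racah sum were used for classical symbols by Gurau \cite{G}, and in the volume formula of Murakami and Yano \cite{MY}. Contour integrals are also the main tool for the related $b$-$6j$ symbols, as in \cite{MeY,MWYY}. Our proof has two main points. First, the potential has a single minimum on each vertical half-line, and these minima form a suitable contour for all parameters at once. Second, in types II and III we follow a steepest descent path of the exact integrand, which turns the alternating sum into the integral of a positive function.

\section{Preliminaries}

Results from \cite{BY} and \cite{CM} are numbered as in the arXiv versions.

\subsection{Generalized hyperbolic tetrahedra}\label{ght}

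Label the edges of a tetrahedron so that the triples at the vertices are $(1,2,3)$, $(1,5,6)$, $(2,4,6)$ and $(3,4,5)$. A $6$-tuple $\bal$ is \emph{admissible} if each of these triples satisfies the triangle inequalities and has sum at most $4\pi$. With $c_k=\cos\alpha_k=-\cos\theta_k$, its Gram matrix is
$$G=\begin{bmatrix}1&c_1&c_2&c_6\\c_1&1&c_3&c_5\\c_2&c_3&1&c_4\\c_6&c_5&c_4&1\end{bmatrix}.$$
Suppose $\det G<0$. As $|c_k|\leqslant1$, the reverse Cauchy--Schwarz inequality excludes signature $(1,3)$. So $G$ is the Gram matrix of a basis $\bu_1,\dots,\bu_4$ of the Lorentzian space $\mathbb E^{3,1}$. The vertices of $\Delta$ are vectors $\bv_i$ with $\langle\bu_i,\bv_i\rangle<0$ and $\langle\bu_i,\bv_j\rangle=0$ for $i\neq j$. The product $\langle\bv_i,\bv_j\rangle$ is a negative multiple of $G_{ij}$. Thus $\bv_i$ is regular (timelike), ideal or hyperideal according as $G_{ii}$ is positive, zero or negative.

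If no vertex is hyperideal, then $G_{ij}\neq0$ for $i\neq j$, and $G_{ij}>0$ exactly when $\bv_i$ and $\bv_j$ lie in the same cone. The four lines $\mathbb R\bv_i$ then span a usual hyperbolic tetrahedron $|\Delta|$. The signed volume of \cite[Definition 3.17]{BY} is $\Vol|\Delta|$ in types I and III, and $-\Vol|\Delta|$ in type II. Hence
\begin{equation}\label{types}
\VV=\Vol|\Delta|\ \text{ in type I},\qquad \VV=-\Vol|\Delta|\ \text{ in types II and III}.
\end{equation}

Put
\begin{equation}\label{taueta}
\begin{gathered}
\tau_1=\tfrac{\alpha_1+\alpha_2+\alpha_3}2,\quad\tau_2=\tfrac{\alpha_1+\alpha_5+\alpha_6}2,\quad\tau_3=\tfrac{\alpha_2+\alpha_4+\alpha_6}2,\quad\tau_4=\tfrac{\alpha_3+\alpha_4+\alpha_5}2,\\
\eta_1=\tfrac{\alpha_1+\alpha_2+\alpha_4+\alpha_5}2,\quad\eta_2=\tfrac{\alpha_1+\alpha_3+\alpha_4+\alpha_6}2,\quad\eta_3=\tfrac{\alpha_2+\alpha_3+\alpha_5+\alpha_6}2,
\end{gathered}
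\end{equation}
so that $\sum\tau_i=\sum\eta_j=\sum\alpha_k$. The twelve numbers $\eta_j-\tau_i$ are the numbers $\frac12(\alpha_k+\alpha_l-\alpha_m)$ with $\{k,l,m\}$ a triple at a vertex. If this triple has half-sum $\tau$, the diagonal cofactor of the vertex is
\begin{equation}\label{cofactor}
4\sin\tau\,\sin(\tau-\alpha_k)\sin(\tau-\alpha_l)\sin(\tau-\alpha_m).
\end{equation}
With the Lobachevsky function $\Lambda(x)=-\int_0^x\log|2\sin t|\,dt$, define
$$\delta=\frac12\sum_i\Lambda(\tau_i)-\frac12\sum_{i,j}\Lambda(\eta_j-\tau_i),\qquad s(\xi)=-\Lambda(\xi)+\sum_i\Lambda(\xi-\tau_i)+\sum_j\Lambda(\eta_j-\xi),$$
$$V=s+\delta,\qquad p(\xi)=\prod_i\sin(\xi-\tau_i),\qquad g(\xi)=\sin\xi\prod_j\sin(\xi-\eta_j),\qquad D=p-g.$$
Note that $s'=\log|g/p|$. Let $I=[\max\tau_i,\min\{\eta_j,2\pi\}]$. We use the following results, of which (1) and (2) go back to \cite{MY,U}.

\begin{theorem}[{\cite[Section 5, Theorems 5.1 and 6.5, Lemma 4.9]{BY}}]\label{known}
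Let $\bal$ be admissible.
\begin{enumerate}[(1)]
\item $D(\xi)=B-A\cos(2\xi-2x_0)$ with $A\geqslant0$, $B$ and $x_0$ real, and $B^2-A^2=\frac1{16}\det G$.
\item If $\det G<0$, then $\Vol(\Delta)$ is the value of $V$ at a zero of $D$, which depends continuously on $\bal$ modulo $\pi$.
\item If $\det G<0$ and some $G_{ii}<0$, then $\Vol(\Delta)=\max_IV$.
\item If $G_{ii}<0$, the three angles $\theta_k$ at that vertex have sum less than $\pi$.
\end{enumerate}
\end{theorem}

By (1), if $D\not\equiv0$ then it has at most two zeros modulo $\pi$, counted with multiplicity. They are real and simple exactly when $\det G<0$, and at each zero
\begin{equation}\label{Dprime}
D'(\xi)^2=-\tfrac14\det G.
\end{equation}

\subsection{Quantum $6j$-symbols}

Set $N=r/2$, $h=2\pi/r$, $\{x\}=2\sin hx$ and $\{n\}!=\{1\}\cdots\{n\}$. A $6$-tuple $\ba$ of integers in $[0,r-2]$ is \emph{$r$-admissible} if each triple at a vertex satisfies the triangle inequalities and has an even sum which is at most $2(r-2)$. Define $T_i,Q_j$ from $\ba$ by the formulas (\ref{taueta}). Racah's formula gives
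\begin{equation}\label{racah}
Z_r(\ba)=\{1\}\,W\,\Big|\sum_{z=\max T_i}^{\min Q_j}S_z\Big|,\quad W=\bigg|\frac{\prod_{i,j}\{Q_j-T_i\}!}{\prod_i\{T_i+1\}!}\bigg|^{\frac12},\quad S_z=\frac{(-1)^z\{z+1\}!}{\prod_i\{z-T_i\}!\prod_j\{Q_j-z\}!}.
\end{equation}
Here $S_z=0$ for $z>r-2$. With $\alpha_k=h(a_k+1)$ we have $\tau_i=h(T_i+\frac32)$ and $\eta_j=h(Q_j+2)$.

Replacing $a_k$ by $r-2-a_k$ on the edges of a face or of a quadrilateral preserves admissibility and $Z_r$ \cite[Lemma A.3]{DKY}, and it does not change $G$. By such moves one can arrange that at most one color at each vertex exceeds $N-1$ \cite[Lemma 6.3]{BY}. Since $\frac12(a_k+a_l-a_m)\leqslant\min\{a_k,a_l\}$, we may and do assume
\begin{equation}\label{reduced}
0\leqslant Q_j-T_i\leqslant N-\tfrac32\qquad\text{for all }i,j.
\end{equation}
Then $\bal$ lies in the interior $\Omega^\circ$ of the convex polytope
$$\Omega=\{\bal\ |\ 0\leqslant\eta_j-\tau_i\leqslant\pi,\ \tau_i\leqslant2\pi\text{ for all }i,j\}.$$
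On $\Omega^\circ$, the cofactor (\ref{cofactor}) has the sign of $\pi-\tau$.

\begin{lemma}\label{factorial}
Let $0\leqslant n\leqslant r-1$ and $x=h(n+\frac12)$. Then $\log|\{n\}!|=-\Lambda(x)/h+O(\log r)$. If $x$ stays away from $0$, $\pi$ and $2\pi$, then
$$|\{n\}!|=\sqrt N e^{-\Lambda(x)/h}(1+O(h))\ \text{ for }x<\pi,\qquad|\{n\}!|=2\sqrt Ne^{-\Lambda(x)/h}(1+O(h))\ \text{ for }x>\pi.$$
\end{lemma}

\begin{proof}
The first statement is \cite[Lemma 6.1]{BY}. For $x<\pi$, apply Stirling's formula to $n!$ and the midpoint rule to $\log\frac{\sin t}t$. For $x>\pi$, use $|\{n\}!\,\{r-1-n\}!|=r$.
\end{proof}

In particular, for $z\leqslant r-2$,
\begin{equation}\label{terms}
\log W=\delta/h+O(\log r),\qquad\log|S_z|=s\big(h(z+\tfrac32)\big)/h+O(\log r).
\end{equation}

\subsection{A remark on the notations}

The functions above are symmetric in the $\tau_i$ and in the $\eta_j$. Except in the proof of Lemma \ref{quadratic}, we renumber so that $\tau_1\leqslant\dots\leqslant\tau_4$ and $\eta_1\leqslant\eta_2\leqslant\eta_3$, and likewise for $T_i$ and $Q_j$. The letter $C$ denotes absolute constants that may change from line to line. Implied constants are absolute, except in Section \ref{seclead}, where they depend on $\epsilon$.

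\section{Classification of the critical points}

\subsection{The zeros of $D$ and the cofactors}

For an edge $e$ with endpoints $\bv_k,\bv_l$, let $\tau,\tau'$ and $\eta,\eta'$ be those of the numbers (\ref{taueta}) that involve $\alpha_e$, and put
$$\lambda_e(\xi)=\frac{\sin(\xi-\tau)\sin(\xi-\tau')}{\sin(\xi-\eta)\sin(\xi-\eta')}.$$

\begin{lemma}\label{quadratic}
Let $\bal\in\Omega^\circ$ with all $\tau_i\neq\pi$. There are real numbers $k_0$ and $k_2>0$ with $k_0k_2=G_{kk}G_{ll}$ and $\partial\delta/\partial\alpha_e=\frac14\log|k_2/k_0|$, such that at every zero of $D$,
$$k_2\lambda_e^2-2G_{kl}\lambda_e+k_0=0.$$
If no $\alpha_m$ equals $\pi$, then real zeros that are distinct modulo $\pi$ give distinct values of $\lambda_e$.
\end{lemma}

\begin{proof}
Take $e=1$, so that $\{k,l\}=\{3,4\}$. Put $\psi=2\xi-\eta_3$ and
$$b_1=\cos\eta_3,\quad b_2=\cos(\tau_1-\tau_2),\quad b_3=\cos(\tau_3-\tau_4),\quad b_4=\cos(\eta_1-\eta_2).$$
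As $p$ and $g$ have no common zero, neither vanishes at a zero of $D$. At such a zero, $\lambda=\lambda_1(\xi)$ satisfies
$$\lambda=\frac{b_2-\cos(\psi-\alpha_1)}{b_4-\cos(\psi-\alpha_1-\alpha_4)}=\frac{b_1-\cos\psi}{b_3-\cos(\psi-\alpha_4)}.$$
So the sinusoid $\varphi(t)=\cos t-\lambda\cos(t-\alpha_4)$ has $\varphi(\psi)=b_1-\lambda b_3$ and $\varphi(\psi-\alpha_1)=b_2-\lambda b_4$. If $\lambda$ is real and $\sin\alpha_1\sin\alpha_4\neq0$, these two values determine $\psi$ modulo $2\pi$, which proves the last claim. Substitute them in the identity
$$\varphi(\psi)^2+\varphi(\psi-\alpha_1)^2-2c_1\varphi(\psi)\varphi(\psi-\alpha_1)=(1-c_1^2)(1-2\lambda c_4+\lambda^2).$$
Since $b_1b_3+b_2b_4=c_2c_6+c_3c_5$ and $b_1b_4+b_2b_3=c_2c_5+c_3c_6$, the coefficient of $\lambda$ in the difference of the two sides is
$$2\big((1-c_1^2)c_4-c_2c_6-c_3c_5+c_1(c_2c_5+c_3c_6)\big)=-2G_{34}.$$
The other two coefficients factor as in (\ref{cofactor}):
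\begin{align*}
k_0&=b_1^2+b_2^2+c_1^2-2c_1b_1b_2-1=4\sin\tau_1\sin\tau_2\sin(\tau_1-\alpha_1)\sin(\tau_2-\alpha_1),\\
k_2&=b_3^2+b_4^2+c_1^2-2c_1b_3b_4-1=4\sin(\tau_1-\alpha_2)\sin(\tau_1-\alpha_3)\sin(\tau_2-\alpha_5)\sin(\tau_2-\alpha_6).
\end{align*}
The formulas for $k_0k_2$ and $\partial\delta/\partial\alpha_1$ can be read off from these.
\end{proof}

\begin{lemma}\label{hyperideal}
If $\bal\in\Omega^\circ$ and $\tau_4>\pi$, then $\det G<0$. Moreover, $D$ has exactly one zero $\xi_+$ in $I$, and it is the unique maximum point of $s$ on $I$.
\end{lemma}

\begin{proof}
In the interior of $I$ the function $g/p$ is positive. It tends to $\infty$ at the left end and to $0$ at the right end. So $D$ has an odd number of zeros in $I$, hence a single simple one.
\end{proof}

\subsection{The potential and the contour}

On the upper half-plane, let $L(\xi)=\log(2\sin\xi)$ be the branch that is real on $(0,\pi)$, and let $\mathcal L(\xi)=-\int_0^\xi L$. Define
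$$\Phi(\xi)=-2\pi\ii\xi-\mathcal L(\xi)+\sum_i\mathcal L(\xi-\tau_i)-\sum_j\mathcal L(\xi-\eta_j),\qquad u=\re\Phi.$$
Then $u=s$ on the real line, $e^{\Phi'}=g/p$, and
$$\Phi'(\xi)=-2\pi\ii+\log(1-e^{2\ii\xi})+\sum_j\log(1-e^{2\ii(\xi-\eta_j)})-\sum_i\log(1-e^{2\ii(\xi-\tau_i)}).$$
Hence $u$ is $\pi$-periodic, $u-2\pi\im\xi$ is bounded by an absolute constant, and $\Phi'\to-2\pi\ii$ as $\im\xi\to\infty$. Also,
\begin{equation}\label{modulus}
u(\xi)-u(\xi')=O(h\log r)\qquad\text{if }\xi-\xi'=O(h).
\end{equation}
We extend $u$ and $V=u+\delta$ to the whole plane by $u(\bar\xi)=u(\xi)$.

Now let $\bal\in\Omega^\circ$ with $\tau_4<\pi$. Let $\sigma_1\leqslant\dots\leqslant\sigma_4$ be the numbers $\pi,\eta_1,\eta_2,\eta_3$ in increasing order, so that $\tau_4<\sigma_1$ and $\sigma_4<\tau_1+\pi$. For real $x\in(\sigma_4-\pi,\tau_1+\pi)$ other than these points,
\begin{equation}\label{boundary}
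\im\Phi'(x)=\pi\big(\#\{i\ |\ \tau_i<x\}-\#\{j\ |\ \sigma_j<x\}-3\big).
\end{equation}
This vanishes exactly on the two intervals $J_L=(\tau_3,\tau_4)$ and $J_R=(\sigma_1,\sigma_2)$, which may be empty.

\begin{proposition}\label{path}
Let $\bal\in\Omega^\circ$ with $\tau_4<\pi$. On each half-line $x+\ii[0,\infty)$, the function $u$ decreases strictly to a minimum point $\gamma(x)$, possibly real, and then increases strictly. The path $\gamma(x)$, $\tau_3\leqslant x\leqslant\sigma_2$, is continuous and has real endpoints. Along it, $u$ increases strictly up to a point $\zeta$ with $\Phi'(\zeta)=0$, and then decreases strictly. Moreover:
\begin{enumerate}[(1)]
\item If $\det G>0$, then $\zeta$ is not real and $\re\Phi''(\zeta)<0$.
\item If $\det G=0$, then $\zeta$ is a double zero of $D$ in $J_L$ or $J_R$.
\item If $\det G<0$, then $D$ has two zeros in the same interval $J_L$ or $J_R$. They are a local maximum $\xi_+=\zeta$ and a local minimum $\xi_-$ of $s$, with $\xi_+<\xi_-$ in $J_L$ and $\xi_-<\xi_+$ in $J_R$. There is a path that leaves $\xi_-$ vertically and along which $u$ decreases strictly, ending at $\sigma_2$ in the case of $J_L$ and at $\tau_3$ in the case of $J_R$.
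\end{enumerate}
\end{proposition}

\begin{proof}
Fix $x\in\mathbb R$. The imaginary part of $g/p=1-D/p$ at $x+\ii y$ is $-\im\big(D(x+\ii y)p(x-\ii y)\big)/|p|^2$. The numerator is odd in $y$ and is a Laurent polynomial of degree at most $3$ in $e^{2y}$. So it is $\sinh2y$ times a polynomial of degree at most $2$ in $\cosh2y$. Unless it vanishes identically, it therefore has at most two zeros $y>0$, counted with multiplicity.

Suppose $\im\Phi'(x+\ii y)$ vanishes at some $y>0$. As it tends to $-2\pi$, it takes the value $-\pi$ at some larger $y$, and this accounts for both zeros. Thus $\im\Phi'=-\partial_yu$ is either negative for all $y>0$, or has a single simple zero, where it passes from positive to negative. This proves the first claim. The minimum point is unique and has bounded height, so it is continuous in $x$.

By (\ref{boundary}), $\gamma(x)$ is real for $x$ just outside $[\tau_3,\sigma_2]$, and so by continuity at both endpoints. It is not real for $\tau_4<x<\sigma_1$. Nor is it real at $x=\tau_4$ if $\tau_3<\tau_4$, or at $x=\sigma_1$ if $\sigma_1<\sigma_2$, because there $\im\Phi'\to\pi/2$ as $y\to0$. So for $\tau_3<x<\sigma_2$, the function $\Phi'$ is finite and real at $\gamma(x)$. By the envelope theorem, $m(x)=u(\gamma(x))$ is differentiable there, with
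$$m'(x)=\Phi'(\gamma(x))=\log(g/p)(\gamma(x)).$$
This tends to $+\infty$ at $\tau_3$ and to $-\infty$ at $\sigma_2$. Hence $m'$ has a zero, and each of its zeros gives a zero of $D$ on $\gamma$. Note that $D\not\equiv0$, since $D(\eta_1)=p(\eta_1)\neq0$.

If $\det G\geqslant0$, then $D$ has only one zero modulo $\pi$ in the closed upper half-plane. This gives (1) and (2), the inequality in (1) being $\partial_y^2u>0$.

If $\det G<0$, then $D$ has a zero in $J_L$ or $J_R$. The function $s'=\log(g/p)$ tends to $+\infty$ at both ends of $J_L$, and to $-\infty$ at both ends of $J_R$. So both zeros lie in the same interval, in the stated order. At $\xi_-$ we have $\partial_yu=0$ and $\partial_y^2u=-s''<0$, so $\gamma(\xi_-)$ is not real. Thus $m'$ vanishes only at $\xi_+$. The path in (3) rises from $\xi_-$ to $\gamma(\xi_-)$ and then follows $\gamma$ away from $\xi_+$.
\end{proof}

\begin{proposition}\label{classification}
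In cases (2) and (3) of Proposition \ref{path}, all $G_{kl}$ are positive if and only if the zeros lie in $J_R$ and $\sigma_1=\pi$. In case (3), $\Delta$ is
\begin{enumerate}[(a)]
\item of type I if the zeros lie in $J_R=(\pi,\eta_1)$,
\item of type II if they lie in $J_L$, and
\item of type III if they lie in $J_R=(\eta_1,\min\{\eta_2,\pi\})$.
\end{enumerate}
\end{proposition}

\begin{proof}
In Lemma \ref{quadratic} we have $k_0,k_2>0$, so $G_{kl}$ has the sign of $\lambda_e$ at a real zero of $D$. In (a), every $\lambda_e$ is positive. In (b), it is negative exactly for the three edges occurring in $\tau_4$. In (c), it is negative exactly for the four edges occurring in $\eta_1$.
\end{proof}

\section{The critical values and the volume}

If $\bal\in\Omega^\circ$ and $\tau_4\geqslant\pi$, then $D$ has a real zero, by Lemma \ref{hyperideal} or because $D(\pi)=0$. So $\det G>0$ forces $\tau_4<\pi$, and then $G$ is positive definite by (\ref{cofactor}). Together with Proposition \ref{path}, this shows that for every $\bal\in\Omega^\circ$, $D$ has exactly two zeros $\xi_1,\xi_2$ modulo $\pi$, counted with multiplicity. They vary continuously with $\bal$. For usual hyperbolic tetrahedra the next identity is known from \cite{MY}.

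\begin{lemma}\label{sum}
$V(\xi_1)+V(\xi_2)=0$ for all $\bal\in\Omega^\circ$.
\end{lemma}

\begin{proof}
Suppose that $\det G\neq0$ and that no $\tau_i$ or $\alpha_k$ equals $\pi$. A real zero is a critical point of $s$, and a non-real zero is a critical point of $u$ by Proposition \ref{path}. So
$$\frac{\partial}{\partial\alpha_e}V(\xi_m)=\frac12\log|\lambda_e(\xi_m)|+\frac14\log\Big|\frac{k_2}{k_0}\Big|,\qquad m=1,2.$$
The numbers $\lambda_e(\xi_1)$ and $\lambda_e(\xi_2)$ are the two roots of the quadratic in Lemma \ref{quadratic}. For real zeros this is the last claim of that lemma. For non-real zeros it holds because Jacobi's identity gives $G_{kl}^2-G_{kk}G_{ll}=-\sin^2\alpha_e\det G<0$. Their product is $k_0/k_2$, so the differential of $V(\xi_1)+V(\xi_2)$ vanishes.

The sum is continuous on the convex set $\Omega^\circ$, and we excluded only a proper analytic subset, so it is constant. Now let all $\alpha_k$ be equal and tend to $0$. Then $\det G>0$ and $s(\tau_3)\leqslant u(\zeta)\leqslant\max s$, while $s$ and $\delta$ tend uniformly to $0$. So the constant is $0$.
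\end{proof}

\begin{proposition}\label{values}
The function $\VV$ is continuous on $\Omega$. For $\bal\in\Omega^\circ$,
$$\VV(\bal)=\begin{cases}\max_IV&\text{if }\tau_4\geqslant\pi,\\V(\zeta)&\text{if $\tau_4<\pi$ and }\det G\geqslant0,\\V(\xi_+)=-V(\xi_-)&\text{if $\tau_4<\pi$ and $\Delta$ is of type I},\\V(\xi_-)=-V(\xi_+)&\text{if $\tau_4<\pi$ and $\Delta$ is of type II or III}.\end{cases}$$
\end{proposition}

\begin{proof}
On $\Omega\cap\{\det G<0\}$, the volume is continuous by Theorem \ref{known}\,(2). The locus of type III is closed in this set, because the cofactors $G_{kl}$, $k\neq l$, do not vanish when no vertex is hyperideal. It is also open. Indeed, at each vertex of a tetrahedron of type III the angles are $\theta',\pi-\theta'',\pi-\theta'''$, where $\theta',\theta'',\theta'''$ are the angles of the spherical or Euclidean link in $|\Delta|$. Their sum exceeds $\pi$, so by Theorem \ref{known}\,(4) nearby admissible $6$-tuples have no hyperideal vertex. Thus $\VV$ is continuous where $\det G\neq0$.

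By Lemma \ref{sum}, Theorem \ref{known}\,(2) and continuity, $|\VV|=\frac12|s(\xi_1)-s(\xi_2)|$ on $\Omega\cap\{\det G<0\}$. At a point with $\det G=0$, either $D$ has a double zero, or $D\equiv0$ and $s$ is constant. In both cases $|\VV|$ tends to $0$ there.

The first line of the formula is Theorem \ref{known}\,(3) when $\tau_4>\pi$, and follows by continuity when $\tau_4=\pi$. The second is Lemma \ref{sum}. In the last two, $V(\xi_+)=-V(\xi_-)$ is positive and one of these values is $\Vol(\Delta)$. So $V(\xi_+)=\Vol|\Delta|$, and (\ref{types}) applies.
\end{proof}

\begin{proposition}\label{phase}
If $\bal\in\Omega^\circ$ and $\det G>0$, and $\Delta$ is the spherical tetrahedron with dihedral angles $\theta_k$, then $\im\Phi(\zeta)=\pi^2-\pi\sum_k\alpha_k-\Vol(\Delta)$.
\end{proposition}

\begin{proof}
These $\bal$ are the points of $(0,\pi)^6$ with $G$ positive definite, and they form a connected set. We have $\partial\im\Phi(\zeta)/\partial\alpha_e=\frac12\phi_e$, where
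$$\phi_e=\im\big(L(\zeta-\tau)+L(\zeta-\tau')-L(\zeta-\eta)-L(\zeta-\eta')\big)$$
is a continuous argument of $\lambda_e(\zeta)$. By Lemma \ref{quadratic}, $\cos\phi_e=G_{kl}/\sqrt{G_{kk}G_{ll}}=\cos\ell_e$, where $\ell_e\in(0,\pi)$ is the length of $e$. The function $t\mapsto\im L(\zeta-t)$ increases strictly and gains $\pi$ over a period, so $\phi_e>-2\pi$.

Let all $\alpha_k$ be equal and increase to $\arccos(-\frac13)$, so that $\Delta$ shrinks to a point. In the limit $J_L$ is empty and $\sigma_1=\pi$, so $\zeta$ tends to a point of $(\pi,\eta_1)$ and $\phi_e\to-2\pi$. Hence $\phi_e=\ell_e-2\pi$ everywhere. By the Schl\"afli formula $d\Vol(\Delta)=-\frac12\sum\ell_e\,d\alpha_e$, the two sides of the claimed identity have the same differential. They agree in the limit, since $\im\Phi=\pi^2-\pi\sum\eta_j$ on $(\pi,\eta_1)$.
\end{proof}

\section{Growth of quantum $6j$-symbols}\label{growth}

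Let $\ba$ satisfy (\ref{reduced}). In the ratio
$$\frac{S_z}{S_{z-1}}=-\frac{\{z+1\}\prod_j\{Q_j-z+1\}}{\prod_i\{z-T_i\}},$$
every factor other than $\{z+1\}$ is positive. So the nonzero terms with $h(z+\frac32)\geqslant\pi$ all have the same sign. When $\tau_4\geqslant\pi$, these are all the terms. In Sections \ref{upperb} and \ref{lowerb} we assume $\tau_4<\pi$, that is, $T_4\leqslant N-\frac52$.

\subsection{The contour integral and the upper bound}\label{upperb}

The variables $w$ and $\xi$ are always related by $\xi=h(w+\frac32)$. Define the meromorphic function
$$F(w)=\sin^2(\pi w)\;\frac{\prod_{k=-1}^{T_1-1}\{w-k\}}{\prod_{j=1}^3\prod_{k=T_{j+1}}^{Q_j}\{w-k\}}.$$
It is real on the real line, and its zeros and poles lie in $\frac12\ZZ$. Since $\{x\}$ vanishes exactly on $N\ZZ$ and $N$ is not an integer, (\ref{reduced}) gives the following in the range $Q_1-N<w<T_4+N$.
\begin{enumerate}[(F1)]
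\item The integer poles are $T_4,\dots,Q_1$, and they are simple.
\item The integer zeros are the $k<T_3$ and the $k>Q_2$. The order is $1$, increased by $1$ for each of the conditions $k<T_2$, $-1\leqslant k<T_1$, $k>Q_3$ that holds.
\item The non-integer zeros are $N-1,N,\dots,N+T_1-1$, and they are simple. The non-integer poles have order at most $2$, and satisfy $w\leqslant Q_3-N$ or $w\geqslant T_2+N$.
\end{enumerate}
For integers $T\leqslant z\leqslant Q$, the function $\sin(\pi w)/\prod_{k=T}^Q\{w-k\}$ takes the value $\frac N2(-1)^Q/(\{z-T\}!\{Q-z\}!)$ at $w=z$. Therefore
$$\operatorname*{Res}_{w=z}F=(-1)^{Q_1+Q_2+Q_3}\frac{N^3}{8\pi}S_z,\qquad T_4\leqslant z\leqslant Q_1.$$
Let $\beta$ be a path in the upper half-plane joining two real points, between which $F$ has no non-integer pole. The residue theorem, applied to $\beta$ and its mirror image, gives
\begin{equation}\label{residue}
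\Big|\sum_{z\text{ between the ends of }\beta}S_z\Big|=\frac8{N^3}\Big|\im\int_\beta F\,dw\Big|.
\end{equation}

Fix an absolute constant $Y$ such that $u>\max s+1$ for $\im w\geqslant Yr$.

\begin{lemma}\label{crude}
Let $|\im w|\leqslant2Yr$, and let $k\in\frac12\ZZ$ be nearest to $w$. Then
$$\log|F(w)|=u(\xi)/h+\ord_kF\cdot\log\min\{|w-k|,1\}+O(\log r).$$
\end{lemma}

\begin{proof}
We have
$$u(\xi)=2\pi|\im\xi|+\int_0^{\tau_1}\log|2\sin(\xi-t)|\,dt-\sum_j\int_{\tau_{j+1}}^{\eta_j}\log|2\sin(\xi-t)|\,dt.$$
The factor $\sin^2\pi w$ accounts for the first term and for its share of $\ord_kF$. In each of the four products, at most one factor vanishes at $k$, and it contributes $\log\min\{|w-k|,1\}+O(\log r)$. The logarithms of the moduli of the other factors are $O(\log r)$. Multiplied by $h$, they form a Riemann sum of mesh $h$ for the corresponding integral. The integrand has a bounded number of intervals of monotonicity and at worst logarithmic singularities, so the error of this Riemann sum is $O(h\log r)$.
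\end{proof}

\begin{proposition}\label{upper}
If $\det G\geqslant0$, or if $\Delta$ is of type II or III, then $|\sum_zS_z|\leqslant r^Ce^{(\VV-\delta)/h}$. If $\Delta$ is of type I, then the sum of the terms with $h(z+\frac32)<\xi_-$ has absolute value at most $r^Ce^{s(\xi_-)/h}$.
\end{proposition}

\begin{proof}
Take the path $\gamma$ if $\det G\geqslant0$, and the path of Proposition \ref{path}\,(3) otherwise. The maximum of $u$ on it is $u(\zeta)$ or $s(\xi_-)$, respectively. Except in type I, this equals $\VV-\delta$ by Proposition \ref{values}. In the $w$-plane, the left end lies in $[T_3,T_4]$. Except in type I, the right end lies in $[Q_1+\frac12,Q_2+\frac12]$.

Replace the path by a simple path in the grid $\{\re w\in\frac14+\frac12\ZZ\}\cup\{\im w\in\ZZ_{>0}\}$ that stays within bounded distance of it and meets the real axis only at its ends. Choose the ends so that exactly the required poles lie between them. This path has length $O(r^2)$ and stays at distance at least $\frac14$ from $\frac12\ZZ$. Now apply (\ref{residue}), Lemma \ref{crude} and (\ref{modulus}).
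\end{proof}

\subsection{The lower bound in types II and III}\label{lowerb}

\begin{proposition}\label{lower}
There is an absolute constant $C_1$ such that if $\Delta$ is of type II or III and $s(\xi_+)-s(\xi_-)\geqslant C_1h\log r$, then $|\sum_zS_z|\geqslant r^{-C}e^{s(\xi_-)/h}$.
\end{proposition}

\begin{proof}
We take $C_1$ large compared with the implied constants below. As $s$ is bounded, this also makes $r$ large. The proof has four steps.

\medskip\noindent\emph{Step 1. A real critical point of $F$.} Let $w_+\in\frac14+\frac12\ZZ$ be nearest to the point corresponding to $\xi_+$. Let $w_*=T_4$ in type II and $w_*=Q_1$ in type III. By Proposition \ref{classification} and (F1)--(F3), $F$ has no zero or pole between $w_+$ and the pole $w_*$, and no zero within distance $\frac12$ of $w_+$. Let $w_0$ minimize $|F|$ on the segment from $w_+$ to $w_*$, and let $\xi_0$ correspond to $w_0$. Up to $O(h)$, this segment runs from $\xi_+$ through $\xi_-$ to an end of $J_L$ or $J_R$, and there the minimum of $s$ is $s(\xi_-)$. So Lemma \ref{crude} gives
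\begin{equation}\label{w0}
\log|F(w_0)|=s(\xi_-)/h+O(\log r)=s(\xi_0)/h+O(\log r).
\end{equation}
By the hypothesis, $|w_0-w_+|>\frac14$. Put $f=F/F(w_0)$. Then $f\geqslant1$ between $w_+$ and $w_*$, and $f<0$ for a distance $\frac12$ beyond $w_*$. Hence
\begin{equation}\label{real}
f(x)\notin[0,1)\qquad\text{for real $x$ with }|x-w_0|\leqslant\tfrac14.
\end{equation}

\medskip\noindent\emph{Step 2. The steepest descent path.} Consider the rectangle of height $Yr$ over $[w_+,w_++N]$ in type II, and over $[w_+-N,w_+]$ in type III. Since $\gamma(\xi_+)=\xi_+$ and $u$ is periodic, $u\geqslant s(\xi_+)-O(h\log r)$ on its vertical sides. By Lemma \ref{crude}, $|f|>1$ on these sides and on the top.

As $w_0$ is a local minimum of $f$ on the real line, an arc on which $f$ is real and decreasing leaves $w_0$ into the upper half-plane. Continue this arc, choosing any descending branch at a critical point. It cannot leave the rectangle, and the zeros of $f$ are real, so it reaches the real axis at a first point $w_1$. We obtain a simple piecewise analytic arc $\beta(t)$, $t_1\leqslant t\leqslant1$, with
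$$f(\beta(t))=t,\qquad\beta(1)=w_0,\qquad\beta(t_1)=w_1,\qquad0\leqslant t_1<1.$$

\medskip\noindent\emph{Step 3. The poles between $w_0$ and $w_1$ are exactly $T_4,\dots,Q_1$.} Let $\arg f$ be the continuous argument on the upper half-plane that vanishes at $w_0$, and hence on $\beta$. Its boundary value at a real point $x$ is $\pm\pi\nu(x)$, where $\nu(x)$ is the number of poles minus the number of zeros between $w_0$ and $x$, with multiplicity. The point $w_1$ is not a pole, and $0$ lies between the two one-sided limits of $\nu$ at $w_1$. Also $w_1$ is not between $w_+$ and $w_*$, since $f\geqslant1$ there. So $w_1$ lies beyond $w_*$.

On $(T_4,Q_1)$ we have $\nu\geqslant1$. In type III there are no zeros in this interval. In type II the zeros in it alternate with the poles, and the first zero $N-1$ comes after at least two poles. Thus $w_1$ lies beyond all of $T_4,\dots,Q_1$. It remains to show that it comes before the non-integer poles. We use $\sum T_i=\sum Q_j$.

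In type II, let $M=T_2+N-\frac12$. Just to the right of this integer,
$$\nu=(Q_1-T_4+1)-(M-Q_2)-(M-Q_3)-(T_1+1)=T_3-T_2-2N+1\leqslant-3.$$
In type III, let $M=Q_3-N+\frac12$, so that $M\leqslant T_1-1$. Just to the left of this integer,
\begin{align*}
\nu&=(Q_1-T_4+1)-(T_3-M)-(T_2-M)-(T_1-\max\{M,-1\})\\
&=Q_3-Q_2-2N+2+\max\{M,-1\}\leqslant-3,
\end{align*}
because $Q_3-Q_2\leqslant N-\frac32$ and $T_1-1\leqslant N-\frac72$. In both types, each further pole on the base of the rectangle has order at most $2$, and the next integer is a zero of order at least $2$. So $\nu\leqslant-1$ beyond $M$, and $w_1$ is not beyond $M$. This proves the claim.

Let $y(t)=\im\beta(t)$. As $y$ vanishes at both ends, (\ref{residue}) and an integration by parts give
\begin{equation}\label{positive}
\Big|\sum_zS_z\Big|=\frac8{N^3}|F(w_0)|\,\Big|\int_{t_1}^1t\,dy(t)\Big|=\frac8{N^3}|F(w_0)|\int_{t_1}^1y(t)\,dt.
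\end{equation}

\medskip\noindent\emph{Step 4. The last integral is at least $r^{-C}$.} Write
$$f=e^{\chi}\prod_{k\in\frac12\ZZ,\ |k-w_0|\leqslant6}(w-k)^{\ord_kF}$$
on the disc $|w-w_0|\leqslant5$. By Lemma \ref{crude}, (\ref{modulus}) and (\ref{w0}), $\re\chi=O(\log r)$ there. So $\chi'=O(\log r)$ on the disc $U=\{|w-w_0|\leqslant4\}$. If $k$ is a zero of $f$, then $|f|\leqslant r^C|w-k|$ near $k$. If $k$ is a pole, then $|f|\leqslant1$ forces $|w-k|\geqslant r^{-C}$. It follows that
\begin{equation}\label{lip}
|f'|\leqslant r^C\quad\text{at the points of $U$ where }|f|\leqslant1.
\end{equation}

By (\ref{real}), $\beta$ reaches the circle $|w-w_0|=\frac14$. Let it first do so at $t=t_*$. Suppose $\max\{t_*,\frac12\}\leqslant t<1$. On the vertical segment from $\beta(t)$ to the real axis, $f$ starts at $t$, and by (\ref{real}) it leaves the open disc of radius $1-t$ about $t$. So (\ref{lip}) gives $y(t)\geqslant r^{-C}(1-t)$. It therefore suffices to prove $1-t_*\geqslant r^{-C}$.

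Let $H$ be $f-1$ times the monic polynomial that clears the poles of $f$ in $U$. Then $|H|\leqslant r^C$ on $U$, and $|H|\leqslant C(1-t_*)$ on $\beta([t_*,1])$. This arc joins the center of $U$ to the circle of radius $\frac14$. By the two-constants theorem and Beurling's projection theorem \cite[Chapter 4]{Ra}, there is an absolute $c>0$ such that
\begin{equation}\label{two}
|H|\leqslant r^C(1-t_*)^c\qquad\text{for }|w-w_0|\leqslant2.
\end{equation}
On the other hand,
$$\frac{f(w)}{f(w-1)}-1=\frac{\{w+1\}\prod_j\{w-Q_j-1\}-\prod_i\{w-T_i\}}{\prod_i\{w-T_i\}}.$$
The numerator is $e^{-4\ii hw}$ times a polynomial of degree at most $4$ in $e^{2\ii hw}$. At $w=T_4$ it is a product of four nonzero numbers $\{k\}$ with $k\in\ZZ$, so its modulus is at least $r^{-C}$. By Lagrange interpolation at five equally spaced points, its modulus is at least $r^{-C}$ at some point $w$ of the segment $w_0+\ii+[0,1]$. The denominator is bounded there. So $|f-1|\geqslant r^{-C}$ at $w$ or at $w-1$, and then $|H|\geqslant r^{-C}$ at that point. With (\ref{two}), this gives $1-t_*\geqslant r^{-C}$. The proposition now follows from (\ref{w0}) and (\ref{positive}).
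\end{proof}

\subsection{Proofs of Theorems \ref{uniform} and \ref{main}}

\begin{proof}[Proof of Theorem \ref{uniform}]
By (\ref{racah}) and (\ref{terms}), we must compare $|\sum S_z|$ with $e^{(\VV-\delta)/h}$. Some $G_{ii}\leqslant0$ exactly when $\tau_4\geqslant\pi$. In that case the terms have one sign, so as in \cite{C,BY} we get $\log|\sum S_z|=\max_Is/h+O(\log r)$. Both bounds then follow from Proposition \ref{values}.

Let $\tau_4<\pi$. If $\det G\geqslant0$, only the upper bound is claimed, and it is Proposition \ref{upper}. If $\det G<0$, then $s(\xi_+)-s(\xi_-)=2|\VV|$ by Proposition \ref{values}. In types II and III, the two bounds are Propositions \ref{upper} and \ref{lower}. In type I, split the sum at $\xi_-$. The first part is at most $r^Ce^{s(\xi_-)/h}$ by Proposition \ref{upper}. In the second part the terms have one sign, because $\xi_->\pi$, and the maximum of $s$ on $[\xi_-,\eta_1]$ is $s(\xi_+)=\VV-\delta$. This gives the upper bound. When $\VV$ exceeds a large multiple of $h\log r$, the second part is $e^{s(\xi_+)/h+O(\log r)}$ and dominates the first, which gives the lower bound.
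\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Passing to subsequences, we may assume that the same moves bring every $\ba^{(r)}$ to the form (\ref{reduced}). These moves do not change $G$, so we may assume $\bal\in\Omega$. Then $\VV\big(h(\ba^{(r)}+1)\big)\to\VV(\bal)$ by Proposition \ref{values}, and Theorem \ref{uniform} gives $\limsup\leqslant\VV(\bal)$ in all cases. Suppose $G$ is not positive semidefinite. Then either some $G_{ii}<0$, or all $G_{ii}\geqslant0$ and $\det G<0$, in which case $\VV(\bal)\neq0$ by (\ref{types}). Either way, the lower bound of Theorem \ref{uniform} applies for large $r$.
\end{proof}

\section{The leading terms}\label{seclead}

By (\ref{cofactor}), the hypothesis of Theorem \ref{leading} confines $\bal$ to a compact subset of $\Omega^\circ$ on which all $\tau_i\neq\pi$. On this set the zeros of $D$ stay away from those of $p$ and $g$. To prove uniform estimates, we may assume that $\bal$ converges as $r\to\infty$. Put $\rho(\xi)=\exp\big(\frac12\sum_iL(\xi-\tau_i)\big)$, so that $\rho^2=16p$.

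\begin{lemma}\label{fine}
Let $\tau_4<\pi$. For $\xi$ in the closed upper half-plane and in a small fixed disc about a limit of $\zeta$ or $\xi_-$,
$$F(w)=\frac{e^{\Phi(\xi)/h}}{4\rho(\xi)}\,E(w)\,(1+O(h)),$$
where $E(w)=\ii\cot\pi w$ if the center of the disc is in $(\pi,\eta_1)$, and $E=1$ otherwise.
\end{lemma}

\begin{proof}
The points $h(k+\frac32)$, $T\leqslant k\leqslant Q$, are the midpoints of a subdivision of $[h(T+1),h(Q+2)]$ with mesh $h$. If $\xi$ stays away from this interval modulo $\pi$, the midpoint rule gives
$$\prod_{k=T}^Q\{w-k\}=\exp\Big(\frac1h\int_{h(T+1)}^{h(Q+2)}L(\xi-t)\,dt\Big)(1+O(h)).$$
If $\xi$ is near an interior point of the interval, write $\{x\}=2hx\cdot\frac{\sin hx}{hx}$. Apply the midpoint rule to the second factor, and Stirling's formula to
$$\prod_{k=T}^Q(w-k)=\frac{\sin\pi(w-Q)}{\pi}\,\Gamma(w-T+1)\Gamma(Q-w+1).$$
This gives the same expression multiplied by $1-e^{2\pi\ii w}$. Near the translate of the interval by $\pi$, the multiplier is $1-e^{2\pi\ii(w-N)}=1+e^{2\pi\ii w}$.

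Now $\sin^2\pi w=\frac14e^{-2\pi\ii\xi/h}(1-e^{2\pi\ii w})^2$. Off the real axis, the multipliers are $1$ up to exponentially small errors. Over $J_L$ and over $(\eta_1,\min\{\eta_2,\pi\})$, exactly two products in the denominator of $F$ acquire a multiplier. Over $(\pi,\eta_1)$ all three do, and so does the numerator. This gives $E$. Finally $h(T_i+1)=\tau_i-\frac h2$, and moving these four endpoints to $\tau_i$ produces $1/\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{leading}]
Let $n$ be the number of $i$ with $\tau_i>\pi$. Lemma \ref{factorial} gives
$$\{1\}W=2hN^2\,2^{-n/2}e^{\delta/h}(1+O(h)).$$

\noindent\emph{Part (1) for $n\geqslant1$ and for type I.} By Lemma \ref{hyperideal} and Section \ref{growth}, only the terms with $\xi=h(z+\frac32)$ near $\xi_+$ matter, up to an exponentially small relative error. They have one sign, and by Lemma \ref{factorial},
$$|S_z|=\frac{e^{s(\xi)/h}}{2N^3\sqrt{p(\xi)}}(1+O(h)).$$
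By (\ref{Dprime}), $|s''|\,p=|D'|=\frac12\sqrt{-\det G}$ at $\xi_+$. So Laplace's method gives
$$\Big|\sum S_z\Big|=N^{-5/2}(-\det G)^{-1/4}e^{s(\xi_+)/h}(1+O(h)),$$
and hence $\kappa=2^{(5-n)/2}$.

\medskip
In the remaining cases $n=0$; for (3) this follows from Lemma \ref{hyperideal} and compactness. Use the contour of Proposition \ref{upper} belonging to the limit of $\bal$. Outside a small disc about the point where $u$ is largest, it contributes an exponentially smaller amount. So by (\ref{residue}) and Lemma \ref{fine}, it remains to evaluate
\begin{equation}\label{local}
\frac{4h}{\pi}\Big|\im\int\frac{e^{(\Phi(\xi)+\delta)/h}}{\rho(\xi)}\,E\,(1+O(h))\,d\xi\Big|
\end{equation}
inside this disc. At a simple zero of $D$ we have $-\rho^2\Phi''=16D'$. So by (\ref{Dprime}), a full Gaussian integral across such a saddle point, multiplied by $4h/\pi$, has modulus
\begin{equation}\label{gauss}
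\frac{4h}\pi\sqrt{\frac{2\pi h}{16|D'|}}\;e^{V/h}=\frac{2^{5/2}\pi}{r^{3/2}|\det G|^{1/4}}\;e^{V/h}.
\end{equation}

\noindent\emph{Part (1) for types II and III.} The contour and its mirror image together cross the real axis vertically at $\xi_-$. So twice the imaginary part in (\ref{local}) is one full Gaussian integral. This gives half of (\ref{gauss}), with $V(\xi_-)=\VV$.

\medskip\noindent\emph{Part (2).} The contour crosses $\zeta$, and $V(\zeta)=0$. Since $D$ has no real zero and $D(\pi)>0$, we have $B>A>0$, and hence $D'(\zeta)=\frac\ii2\sqrt{\det G}$. So the argument of the Gaussian integral is $\im\Phi(\zeta)/h-\frac\pi4$ modulo $\pi$. By Proposition \ref{phase}, this is $\pi N-\Vol(\Delta)/h-\frac\pi4$ modulo $\pi$. As $N\in\frac12+\ZZ$, its sine is $\pm\cos(\Vol(\Delta)/h+\frac\pi4)$.

\medskip\noindent\emph{Part (3).} In the limit, $D=2A\sin^2(\xi-x_0)$ with $x_0=\zeta\in J_L\cup J_R$. Multiplying the identities $D(\tau_i)=-g(\tau_i)$ and using (\ref{cofactor}), we get $(2A)^4p(x_0)^2=\varpi/4^4$ in the limit. For finite $r$, we have $\Phi'=\log(1-D/p)$ and
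$$D=(B-A)+2A\sin^2(\xi-x_0),\qquad B-A=\frac{\det G}{16(A+B)}=O(h^{2/3}).$$
Substitute $\xi=x_0+(hp(x_0)/2A)^{1/3}t$, with the real cube root. Then, locally uniformly in $t$,
$$\big(\Phi(\xi)-\Phi(x_0)\big)/h=Xt-t^3/3+o(1).$$
The zeros of $D$ are at $t=\pm\sqrt X+o(1)$, so Lemma \ref{sum} gives $V(x_0)=o(h)$.

In the limit, the set $\{u<u(\zeta)\}$ has two components in a small upper half-disc about $\zeta$, one on each side of the vertical line through $\zeta$. So $\gamma$ passes from one to the other. We may therefore integrate along the ray $\arg t=0$ and the one of the rays $\arg t=\pm\frac{2\pi}3$ that lies over the upper half-plane. On these rays the integrand is dominated by $e^{C|t|-c|t|^3}$. If $x_0\in(\pi,\eta_1)$, we raise the real ray to $\im w=r^{1/4}$. There $E=1+o(1)$, and $u$ changes by only $o(h)$, because $\partial_yu=0$ on $J_R$. Now
$$\int_{\infty e^{\pm2\pi\ii/3}}^{+\infty}e^{Xt-t^3/3}\,dt=\pi\big(\mathrm{Bi}(X)\mp\ii\,\mathrm{Ai}(X)\big).$$
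Since $F$ is real on the real axis, Lemma \ref{fine} shows that, up to an argument $O(h)$, the number $e^{\Phi(x_0)/h}/\rho(x_0)$ is imaginary if $x_0\in(\pi,\eta_1)$ and real otherwise. By Proposition \ref{classification}, the imaginary part in (\ref{local}) thus selects $\mathcal Y$. The result is
$$h^{4/3}\big(4A^2|p(x_0)|\big)^{-1/6}\big(|\mathcal Y(X)|+o(1)\big)=2^{2/3}h^{4/3}\varpi^{-1/12}\big(|\mathcal Y(X)|+o(1)\big),$$
which is the stated formula.
\end{proof}

\section{Application to the volume conjecture for polyhedra}

Following \cite{B2}, a \emph{generalized hyperbolic polyhedron} $P$ is a convex polyhedron in the affine chart of the Klein model, each of whose edges meets $\mathbb H^3$. It is \emph{proper} if no regular vertex lies on or beyond the polar plane of a hyperideal vertex. Its volume is that of its truncation along these planes. A \emph{blow-up move} replaces a trivalent vertex by a triangle. We regard $P$ as the cone $\{\mathbf x\ |\ \langle\bu_f,\mathbf x\rangle\leqslant0\text{ for all faces }f\}$ in $\mathbb E^{3,1}$, and $\mathbb H^3$ as the upper sheet of the hyperboloid.

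\begin{proof}[Proof of Theorem \ref{poly}]
The triangulation dual to $\Gamma$ bounds a union of tetrahedra $K_1,\dots,K_m$, glued in a tree pattern along $m-1$ interior triangles. The vertices of the $K_i$ are the faces of $P$, and their edges are the edges of $P$. We use the standard fact that the vertices of a convex polytope in an open half-space span a connected subgraph. For the dual polytope it says:
\begin{equation}\label{connected}
\text{for each $\mathbf x$, the faces $f$ with $\langle\bu_f,\mathbf x\rangle>0$ span a connected subgraph of the dual graph.}
\end{equation}

\noindent\emph{Step 1. The tetrahedra.} Four vertices of a convex polytope that are pairwise joined by edges are not coplanar. So the four normals of $K_i$ are independent, and they define a generalized hyperbolic tetrahedron $\Delta_i$ whose dihedral angles are among those of $P$. Each edge of $\Delta_i$ contains an edge of $P$, and so contains a point $a\bv+b\bv'\in\mathbb H^3$ with $a,b>0$. If $\bv$ is in the lower cone, it follows that $\bv'$ is timelike and in the upper cone. Thus either no vertex of $\Delta_i$ is in the lower cone, or exactly one is and the other three are regular. In particular, $\Delta_i$ is not of type III.

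Let $t$ be an interior triangle. Removing $t$ from the dual graph separates the fourth vertices of the two tetrahedra containing it. By (\ref{connected}), the corresponding two $\Delta_i$ therefore have opposite vertices $\bv$ and $-\bv$ at $t$.

\medskip\noindent\emph{Step 2. The bracket.} We check that the colors on $t$ are $r$-admissible for large $r$. Their sum is even, because this holds at every vertex of $\Gamma$. If $\bv$ is hyperideal, the angles on $t$ are those of a hyperbolic triangle, and the admissibility inequalities hold strictly in the limit for all choices of signs in $\pi\pm\theta_e$. Otherwise they are the angles of a spherical or Euclidean triangle, and the inequalities hold strictly if the number of plus signs on $t$ is even. In that case one of $\pm\bv$ is in the lower cone. By Step 1 and induction, all vertices of $P$ on that side of $t$ are regular. Admissibility forces an even number of plus signs at each regular vertex, and hence on $t$.

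So for large $r$, the bracket is up to sign the product of the $m$ quantum $6j$-symbols of the $K_i$, as in \cite[Section 7]{BY}. By Theorem \ref{main} and Step 1, its growth rate is $\sum_i\Vol(\Delta_i)$.

\medskip\noindent\emph{Step 3. The volume.} For a set $S$ of faces, let $C_S=\{\mathbf x\in\mathbb H^3\ |\ \langle\bu_f,\mathbf x\rangle\leqslant0\text{ for all }f\in S\}$. For a vertex $\bv$ of $\Delta_i$ with triple of faces $t$, let $E_{\bv}=\{\mathbf x\in C_t\ |\ \langle\bv,\mathbf x\rangle>0\}$. This set is empty if $\bv$ is in the upper cone, is all of $C_t$ if $\bv$ is in the lower cone, and is the part of $C_t$ beyond the polar plane if $\bv$ is hyperideal. Put
$$\chi_i=\mathbf 1_{C_{K_i}}-\sum_{\bv\text{ a vertex of }\Delta_i}\mathbf 1_{E_{\bv}}.$$
By Step 1, the four sets $E_{\bv}$ are disjoint. So $\chi_i=1$ on what remains of $C_{K_i}$ after they are removed, and $\chi_i=-1$ on the part of each $E_{\bv}$ outside the face opposite to $\bv$. These are the geometric pieces of $\Delta_i$, with the signs of \cite[Definition 3.17]{BY}. Thus $\Vol(\Delta_i)=\int\chi_i$.

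At an interior triangle $t$, we have $\mathbf 1_{E_{\bv}}+\mathbf 1_{E_{-\bv}}=\mathbf 1_{C_t}$ almost everywhere. Moreover, on $\mathbb H^3$,
$$\sum_i\mathbf 1_{C_{K_i}}-\sum_{t\text{ interior}}\mathbf 1_{C_t}=\mathbf 1_P.$$
Indeed, at a point of $P$ the left side is $m-(m-1)$. At a point $\mathbf x\notin P$, the tetrahedra and interior triangles that meet the set in (\ref{connected}) form a nonempty subtree, so the left side is $0$. Therefore $\sum_i\chi_i=\mathbf 1_P-\sum_{\bv}\mathbf 1_{E_{\bv}}$ almost everywhere, where $\bv$ runs over the hyperideal vertices of $P$. As $P$ is proper, these $E_{\bv}$ are the disjoint parts of $P$ removed by truncation. Hence $\sum_i\Vol(\Delta_i)=\Vol(P)$.
\end{proof}

\section{Further problems}

\begin{problem}\label{open}
Is the limit in Theorem \ref{main}\,(2) equal to $0$ for every sequence? By Theorem \ref{leading}\,(2), in the spherical case this asks whether a symbol near a zero of the cosine can vanish or be exponentially small. This appears to be a Diophantine question, and our method does not decide it.
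\end{problem}

\begin{problem}
The volume conjecture for general polyhedra, whose brackets are sums of products of $6j$-symbols, is not settled here. Is there an analogue of the contour of Proposition \ref{path} in several variables that applies to these sums?
\end{problem}

\end{document}
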